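\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\hyp}[1]{\lVert #1\rVert_{\times}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Room}{\mathsf{Room}}
\DeclareMathOperator{\Cor}{\mathsf{Corner}}
\DeclareMathOperator{\Top}{\mathsf{Top}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
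\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Cube crossings in critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In critical Bernoulli percolation on $\Z^d$, a sufficiently flat box is crossed in its short direction with probability bounded away from zero. In the plane the same is true of a square, and this fact underlies most of the critical theory. For $d\ge3$, the corresponding statement for a cube is a long-standing open problem. We prove that in every dimension the probability of a left-right crossing of $[0,n]^d$ does not tend to zero. More precisely, for every $\e>0$ it is bounded below by a positive constant for all $n$ outside a set of upper logarithmic density at most $\e$. The proof involves no gluing of paths. The obstruction to crossing a cube is that long paths might run diagonally, with almost equal widths in two directions, and we exclude this by an anti-concentration estimate for paths in the minimal spanning forest. In a second result we remove the exceptional set whenever annulus crossing probabilities are bounded away from one. Together with a recent estimate of Guo, Li and Zeng, this gives a lower bound for every $n$ in dimension three.
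\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{s:intro}

A basic signature of a critical point is that macroscopic connections occur with non-vanishing probability at every scale. For planar percolation this is made precise by the theory of Russo \cite{Rus78} and Seymour and Welsh \cite{SW78}. One starts from the fact that a square is crossed with probability of order one, and builds longer connections out of crossings that are forced to intersect. Both steps use planarity: the first comes from duality, and the second from the fact that a horizontal and a vertical crossing must meet. In higher dimensions even the first step has been missing, and it is the subject of this article. We begin by fixing the model.

\subsection{Bernoulli percolation}

Let $d\ge2$. Each nearest-neighbor edge of $\Z^d$ is \emph{open} with probability $p$, independently of the others. Throughout the paper $p$ equals the critical value $p_c=p_c(d)\in(0,1)$, and $\P$ denotes the resulting law. We write $\Lambda_n=[-n,n]^d\cap\Z^d$, and $\partial\Lambda_n$ for the set of points of $\ell^\infty$-norm $n$.

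A box $[0,n_1]\times\dots\times[0,n_d]$ is \emph{crossed} if some open path inside the box joins the faces $\{x_1=0\}$ and $\{x_1=n_1\}$. Our object of study is
\begin{equation}\label{e:q}
q(n):=\P\bigl([0,n]^d\text{ is crossed}\bigr).
\end{equation}

\subsection{Crossing probabilities at criticality}

The classical result in general dimension concerns flat boxes.

\begin{theorem}[{\cite[Theorem 5.1]{Kes82}, \cite[Theorem 1]{Aiz97}}]\label{t:easy}
For every $d\ge2$,
\[
\inf_{n\ge1}\P\bigl([0,n]\times[0,3n]^{d-1}\text{ is crossed}\bigr)>0 .
\]
\end{theorem}

Aizenman \cite[Section 2]{Aiz97} conjectured that the same holds for every aspect ratio. The first case in which the crossing direction is no longer the short one is the cube, which leads to the following question:
\begin{center}
\emph{For $d\ge3$, is $q(n)$ bounded away from zero?}
\end{center}
It is recorded as open in, for instance, Damron's survey \cite[Section 1.1]{Dam16}. To our knowledge it was not known whether $q(n)\to0$ in any of the dimensions $3\le d\le10$.

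Let us review what is known nearby. On slabs $\Z^2\times\{0,\dots,k\}^{d-2}$, where enough planarity survives, lower bounds for all aspect ratios were proved in \cite{NTW17,BS17}. For $d>6$, assuming mean-field decay of the two-point function, Aizenman \cite{Aiz97} showed that opposite faces of a cube are connected with probability tending to one if paths may leave the cube. In general dimension, polynomial lower bounds on point-to-point connection probabilities are due to Cerf \cite{Cer15} and van den Berg and Don \cite{BD20}.

There has also been rapid recent progress. The connection inequality conjectured by Kozma and Nitzan \cite{KN24} has been proved (see \cite{Gou26} for an account), so that there is no infinite cluster at $p_c$, and Feng \cite{Fen26} has obtained polynomial decay of the one-arm probability. In dimension three, Guo, Li and Zeng \cite{GLZ26} have established quasi-multiplicativity, and sharp two-point estimates for connections allowed to use a box that is larger by a fixed factor. We will refer to the following part of their work.

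\begin{theorem}[{\cite[Theorem 1.1]{GLZ26}}]\label{t:glz}
Let $d=3$. There are $C,\kappa>0$ such that $\P(\Lambda_r\lr\partial\Lambda_R)\le C(r/R)^\kappa$ for all $1\le r\le R$.
\end{theorem}

\subsection{Crossing the cube}

Our main result is unconditional and holds in every dimension.

\begin{theorem}\label{t:main}
Let $d\ge2$. For every $\e>0$ there is $c=c(d,\e)>0$ such that
\begin{equation}\label{e:main}
\limsup_{R\to\infty}\ \frac1{\log R}\sum_{n\le R:\ q(n)<c}\frac1n\ \le\ \e .
\end{equation}
In particular, $q(n)$ does not tend to zero.
\end{theorem}

The second result removes the exceptional set under an upper bound on crossing probabilities, of the type introduced in \cite{BCKS99}. It even allows the box to be slightly longer than it is wide.

\begin{theorem}\label{t:all}
Let $d\ge2$, and suppose that for some integer $K_0\ge2$,
\begin{equation}\label{e:H}
\sup_{m\ge1}\P(\Lambda_m\lr\partial\Lambda_{K_0m})<1 .
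\end{equation}
Then there is $c>0$ such that for all $n\ge1$,
\[
q(n)\ \ge\ \P\bigl([0,n]\times[0,(1-c)n]^{d-1}\text{ is crossed}\bigr)\ \ge\ c .
\]
\end{theorem}

Theorem \ref{t:glz} implies \eqref{e:H}, and so the question above has a positive answer in three dimensions.

\begin{corollary}\label{c:3d}
For $d=3$ we have $\inf_{n\ge1}q(n)>0$.
\end{corollary}

\begin{remark}[Inputs]
The only percolation results used in the proofs of Theorems \ref{t:main} and \ref{t:all} are Theorem \ref{t:easy} and the BK inequality \cite{BK85}. Corollary \ref{c:3d} depends in addition on the preprint \cite{GLZ26}, whose proof of Theorem \ref{t:glz} uses an estimate from a companion paper announced there.
\end{remark}

\begin{remark}[What remains open]
For $d\ge4$, Theorem \ref{t:main} falls short of a bound valid for every $n$. Hypothesis \eqref{e:H} is unknown for $d=4,5$ and is expected to fail for $d\ge6$. The exceptional set in \eqref{e:main} has two sources: we discard scales at which the number of long paths drops abruptly, and we average over the side length within each remaining dyadic scale.
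\end{remark}

\subsection{Proof ideas}

Write $w_j(\pi)$ for the width of a path $\pi$ in the $j$th coordinate. An open path of $\ell^\infty$-diameter $r$ crosses \emph{some} cube of side $r$ in some direction, and the number of cubes that it crosses is
\begin{equation}\label{e:room}
\Room(\pi):=\prod_{j=1}^d\bigl(r-w_j(\pi)+1\bigr).
\end{equation}
By Theorem \ref{t:easy} such paths exist. The difficulty is that $\Room(\pi)$ is small when the largest width is nearly tied with another, as it is for a path that runs along a diagonal. That independence prevents long straight runs is a familiar theme, going back to Aizenman and Burchard \cite{AB99}. Their argument needs an upper bound such as \eqref{e:H}, and detects deviations of macroscopic size. Without \eqref{e:H}, a box may contain a large number $N$ of disjoint long paths, all of which look straight. We have to show that ties are broken at the much finer scale of the spacing between these paths.

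\medskip\noindent
\textbf{Selecting scales and paths.}
We use only paths of the minimal spanning forest of the open edges. A forest with few disjoint long paths has few long paths altogether, in the sense that they all pass through a small set of \emph{checkpoints} and are determined by the checkpoints they visit. Moreover, a path of the forest of a large region is also a path of the forest of any subregion containing it. So each piece of a long path belongs to a short list that can be read off locally. We work at scales $n$ where the number of disjoint paths of diameter $\delta n$ is comparable to $N$ for each fixed $\delta$. Most scales have this property. Selections of this kind are standard; compare the regular scales of \cite{ADC21} and the records of \cite{GLZ26}.

\medskip\noindent
\textbf{Anti-concentration.}
Consider a path that crosses a slab. Typically, any width that is nearly tied with the thickness of the slab is realized at the two ends of the path. Given the middle of the slab, the two ends are drawn from independent lists. By translation invariance, a given position occurs in such a list with probability $O(N/n^{d-1})$. A small-ball inequality then shows that $\Room(\pi)$ is typically at least of order $n^{d-1}/N$. A direct count of the positions with small $\Room$ would lose a factor $(\log n)^{d-2}$, because of the many ways to distribute a product among its factors. Using the randomness of both ends removes this loss.

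\medskip\noindent
\textbf{Counting cubes.}
It remains to find many slab crossings that fit inside a cube. If a crossing is too wide in some direction, we pass to a subpath that crosses a slab in that direction, and repeat. A mass transport argument shows that each of these at most $d-1$ steps costs a constant factor. For a typical side length this yields order $Nn$ paths, each crossing order $n^{d-1}/N$ cubes. The unknown quantity $N$ cancels, and the BK inequality turns the resulting first moment bound into a lower bound on $q$.

\subsection{Organization of the paper}

Section \ref{s:prelim} introduces the spanning forests and collects the a priori estimates. Theorem \ref{t:main} is proved in Section \ref{s:most}, and Theorem \ref{t:all} in Section \ref{s:all}. Appendices \ref{a:check} and \ref{a:ball} contain the proofs of a combinatorial lemma and of the small-ball inequality.

\section{Spanning forests and a priori estimates}\label{s:prelim}

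\subsection{General notation}

Distances and diameters refer to the $\ell^\infty$ norm, and $\Lambda_n(x)=x+\Lambda_n$. A \emph{path} is a finite self-avoiding nearest-neighbor path, and \emph{disjoint} means vertex-disjoint. For a path $\pi$ we set
\[
w_j(\pi):=\max_{x\in\pi}x_j-\min_{x\in\pi}x_j ,
\]
so that $\diam\pi=\max_jw_j(\pi)$. A path of diameter at least $\ell$ has an initial segment of diameter exactly $\ell$. An integer is \emph{dyadic} if it is a power of two. For $u\in\Z^k$ we write
\[
\hyp{u}:=\prod_{j=1}^k(|u_j|+1).
\]
Constants $C$ are finite and may change from line to line. They may always depend on $d$, and further dependence is indicated where it arises.

\subsection{Minimal spanning forests}

Give the edges i.i.d.\ labels $U_e$, uniform on $[0,1]$, and call $e$ open if $U_e\le p_c$. For a finite set $D\subset\Z^d$, let $F(D)$ be the graph on $D$ consisting of the open edges $e$ in $D$ whose endpoints are not joined in $D$ by a path with all labels smaller than $U_e$. This is the minimal spanning forest of the open subgraph of $D$; see \cite{LPS06}. It has no cycles, it has the same components as that subgraph, and it depends only on the labels in $D$. The definition gives at once:
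\begin{equation}\label{e:mono}
\text{if $D'\subset D$, then every path of $F(D)$ contained in $D'$ is a path of $F(D')$.}
\end{equation}
For $A\subset D$, let $F(A,D)$ be the subgraph of $F(D)$ induced on $A$.

\subsection{Counting long paths}

For a finite forest $F$ in $\Z^d$, let $X_\ell(F)$ be the maximal number of disjoint paths of $F$ of diameter at least $\ell$. Define
\[
Y_\ell(x):=X_\ell\bigl(F(\Lambda_\ell(x),\Lambda_{3\ell}(x))\bigr),\qquad N(\ell):=\E\,Y_\ell(0).
\]

\begin{lemma}\label{l:cover}
If $A+\Lambda_{4\ell}\subset D$, then
\begin{equation}\label{e:cover}
X_\ell(F(A,D))\le\sum_{x\in\ell\Z^d\cap(A+\Lambda_\ell)}Y_\ell(x).
\end{equation}
Moreover, there is $c_0>0$ such that for all $\ell\ge1$,
\begin{equation}\label{e:N}
N(2\ell)\le7^dN(\ell),\qquad N(\ell)\ge\P(Y_\ell(0)\ge1)\ge c_0 .
\end{equation}
\end{lemma}

\begin{proof}
Shorten each path in a maximal family so that its diameter is exactly $\ell$. Such a path lies in $\Lambda_\ell(x)$ for some $x\in\ell\Z^d$. Then $x\in A+\Lambda_\ell$, so $\Lambda_{3\ell}(x)\subset D$, and \eqref{e:cover} follows from \eqref{e:mono}.

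Take $A=\Lambda_{2\ell}$ and $D=\Lambda_{6\ell}$. The sum in \eqref{e:cover} then has $7^d$ terms, which gives the first bound in \eqref{e:N}. Next, Theorem \ref{t:easy} shows that $\P(\Lambda_\ell\lr\partial\Lambda_{2\ell})$ is bounded below: one covers the left face of $[0,2\ell]\times[0,6\ell]^{d-1}$ by boundedly many translates of $\Lambda_\ell$ centered on that face. On the event $\{\Lambda_\ell\lr\partial\Lambda_{2\ell}\}$, the forest $F(D)$ contains a path from $\Lambda_\ell$ to $\partial\Lambda_{2\ell}$. Stopping it at its first visit to $\partial\Lambda_{2\ell}$ shows that $X_\ell(F(A,D))\ge1$. A union bound in \eqref{e:cover} finishes the proof.
\end{proof}

\begin{definition}[Regular scales]
Let $\alpha\ge1$. A dyadic integer $n$ is \emph{$\alpha$-regular} if $N(\ell)\le(n/\ell)^\alpha N(n)$ for all dyadic $\ell\le n$.
\end{definition}

Suppose that $n$ is $\alpha$-regular, that $\ell\le n$ is dyadic, that $\diam A\le2n$, and that $A+\Lambda_{4\ell}\subset D$. Then \eqref{e:cover} gives
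\begin{equation}\label{e:reg}
\E\,X_\ell(F(A,D))\le5^d\,(n/\ell)^{d+\alpha}N(n).
\end{equation}

\begin{lemma}\label{l:density}
There is $C$ such that for all $m\ge 1$, the number of $k\in\{1,\dots,m\}$ for which $2^k$ is not $\alpha$-regular is at most $\frac{3d}{\alpha+3d}\,m+C$.
\end{lemma}

\begin{proof}
Let $f(k)=\log_2N(2^k)+\alpha k$. Then $2^k$ is $\alpha$-regular exactly when $f(k)=\max_{j\le k}f(j)$. By \eqref{e:N}, we have $f(k)-f(k-1)\le\alpha+3d$ and $f(m)-f(0)\ge\alpha m-C$. The running maximum of $f$ increases only at regular scales, each time by at most $\alpha+3d$. So there are at least $(\alpha m-C)/(\alpha+3d)$ of them.
\end{proof}

\subsection{Checkpoints}

The next lemma is a variant of the classical fact that packing and covering numbers agree for subtrees of a tree. It is proved in Appendix \ref{a:check}.

\begin{lemma}\label{l:check}
Every finite forest $F$ in $\Z^d$ has a set of vertices $W$ with $|W|\le2X_\ell(F)$ such that:
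\begin{enumerate}[label={\rm(\alph*)}]
\item every path of $F$ of diameter at least $\ell$ meets $W$;
\item for every vertex $v$ and every $M\ge1$, at most $(2d)^{M+1}$ paths of $F$ start at $v$, end in $W$, and contain at most $M$ points of $W$.
\end{enumerate}
\end{lemma}

We fix such a set $W_\ell(F)$ by a deterministic rule that commutes with translations, and call its elements \emph{checkpoints}. A path as in (b) is called an \emph{$M$-route} of $F$ from $v$; paths with a single vertex are allowed. For $y\in\Z^d$ we abbreviate
\begin{equation}\label{e:local}
F_y:=F(\Lambda_{4\ell}(y),\Lambda_{8\ell}(y)),\qquad W_y:=W_\ell(F_y),
\end{equation}
where the value of $\ell$ will be clear from the context.

\subsection{A small-ball inequality}

The set $\{u\in\Z^k:\hyp u\le V\}$ has order $V(\log V)^{k-1}$ elements. The following estimate, proved in Appendix \ref{a:ball}, has no logarithmic factor.

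\begin{lemma}\label{l:ball}
Let $\mu,\nu:\Z^k\to[0,\rho]$ satisfy $\sum\mu\le S$ and $\sum\nu\le S$. Then for all $V>0$,
\[
\sum_{u,u'\in\Z^k}\mu(u)\nu(u')\,\1\{\hyp{u-u'}\le V\}\le C_k\,S^{3/2}(\rho V)^{1/2}.
\]
\end{lemma}

\section{Crossing the cube at most scales}\label{s:most}

In this section we prove Theorem \ref{t:main}. Fix $\alpha\ge1$ and a large $\alpha$-regular scale $n$. Constants may depend on $\alpha$ but not on $n$. Put
\[
N:=N(n),\qquad F:=F(\Lambda_n,\Lambda_{3n}),\qquad I_n:=(n/8,n/4]\cap\Z .
\]
Let $\Gamma$ be a family of $X_n(F)$ disjoint paths of $F$ of diameter at least $n$, chosen by some deterministic rule. We call them \emph{arms}. Thus $\E|\Gamma|=N$.

\subsection{Geometry of crossings}\label{s:geometry}

\begin{definition}[Crossings]
An \emph{$(i,a,r)$-crossing} is a path with one endpoint in $\{x_i=a\}$, called its \emph{bottom}, the other in $\{x_i=a+r\}$, called its \emph{top}, and all remaining vertices in $\{a<x_i<a+r\}$. We call $i$ its \emph{direction} and $r$ its \emph{span}. It is \emph{confined} if $w_j\le r$ for all $j$.
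\end{definition}

A path whose $i$th coordinate covers $[a,a+r]$ contains an $(i,a,r)$-crossing. Two $(i,a,r)$-crossings that lie on the same path and share an edge coincide. A confined crossing $\pi$ lies in exactly $\Room(\pi)$ cubes $z+[0,r]^d$ with $z\in\Z^d$, where $\Room$ is defined in \eqref{e:room}, and it joins opposite faces of each of them.

Let $\cC$ be the set of all crossings that are subpaths of arms and have span in $I_n$. We measure a random subset $\cS\subset\cC$ by
\[
\mm(\cS):=\frac{\E|\cS|}{Nn^2}.
\]

It is convenient to group together the crossings with a common endpoint. Let $u$ and $u+e$ be consecutive vertices of an arm, in either order. Follow the arm from $u$ through $u+e$ for as long as $\langle x-u,e\rangle$ stays positive. We call the resulting path $\xi$ a \emph{ray}, and $H(\xi):=\max_{x\in\xi}\langle x-u,e\rangle\le2n$ its \emph{height}. For $1\le r\le H(\xi)$, let $\xi[r]$ be the initial segment of $\xi$ up to the first time that $\langle x-u,e\rangle=r$. Every $\pi\in\cC$ of span $r$ equals $\xi[r]$ for exactly two rays, one starting from each endpoint. We call them the \emph{rays of $\pi$}. For $1\le x<r$, the two \emph{$x$-caps} of $\pi$ are the portions between the end of $\xi[r-x]$ and the end of $\xi[r]$. One contains the top of $\pi$ and the other contains the bottom.

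Orient each arm, and sort the rays according to $e$, the value of $\langle u,e\rangle$, and whether they follow the orientation. Then
\begin{equation}\label{e:classes}
\text{the rays fall into at most $4d(2n+1)$ classes, each consisting of disjoint paths.}
\end{equation}
By \eqref{e:reg} with $\ell=n/8$, it follows that
\begin{equation}\label{e:rays}
\E\,\#\{\text{rays of height greater than }n/8\}\le CnN .
\end{equation}

We now show that most crossings have two good properties. The first says that a width close to the span does not stay unchanged when one end is trimmed substantially.

\begin{definition}[Generic crossings]\label{d:generic}
Let $K\ge1$. A crossing $\pi\in\cC$ of span $r$ is \emph{$K$-generic} if for both of its rays $\xi$, all $j$, and all $1\le x<r$,
\begin{equation}\label{e:generic}
w_j(\xi[r-x])\ge\min\{r,w_j(\pi)\}\quad\Longrightarrow\quad x\le K\bigl(|w_j(\pi)-r|+1\bigr).
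\end{equation}
\end{definition}

\begin{lemma}\label{l:generic}
The crossings that are not $K$-generic have $\mm$-measure at most $C/K$.
\end{lemma}

\begin{proof}
Fix a ray $\xi$ of height $H$ and a coordinate $j$. The function $f(r):=w_j(\xi[r])$ is non-decreasing on $\{1,\dots,H\}$. Call $r$ \emph{bad} if there is $1\le x<r$ with
\[
f(r-x)\ge\min\{r,f(r)\}\qquad\text{and}\qquad x>K(|f(r)-r|+1).
\]
By \eqref{e:rays}, it suffices to show that at most $2H/K$ values of $r$ are bad.

First consider the bad $r$ with $f(r)\ge r$. Let $r_1$ be the smallest, and let $r_{m+1}$ be the smallest one exceeding $f(r_m)$. Let $x_m$ be a value of $x$ witnessing that $r_m$ is bad. The intervals $[r_m,f(r_m)]$ cover all the values under consideration, and the $m$th contains fewer than $x_m/K$ integers. Since $f(r_{m+1}-x_{m+1})\ge r_{m+1}>f(r_m)$, we have $r_{m+1}-x_{m+1}>r_m$. Hence $\sum_mx_m\le H$, and there are at most $H/K$ such values.

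Now let $r$ be bad with $v:=f(r)<r$. Then $f$ equals $v$ on $[r-x,r]$, so $0<r-v<|f^{-1}(v)|/K$. Summing over $v$ gives at most $H/K$ further values.
\end{proof}

The second property says that the ends of a crossing are localized in space.

\begin{definition}[Tame crossings]\label{d:tame}
A subpath of an arm is \emph{$\ell$-padded} if the arm continues beyond each of its endpoints by a path of diameter at least $\ell$. For dyadic $g\le\ell\le2^{-11}n$, a crossing $\pi\in\cC$ is \emph{$(\ell,g)$-tame} if
\begin{enumerate}[label={\rm(T\arabic*)}]
\item\label{T1} its $16\ell$-caps have diameter less than $n/64$;
\item\label{T2} its $g$-caps have diameter less than $\ell$;
\item\label{T3} it is $\ell$-padded.
\end{enumerate}
\end{definition}

Since the span exceeds $n/8$, property \ref{T1} implies that the two $16\ell$-caps are disjoint. So are the two $g$-caps, which they contain.

\begin{lemma}\label{l:tame}
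The crossings that are not $(\ell,g)$-tame have $\mm$-measure at most
\[
C\,\frac\ell n+C\Bigl(\frac n\ell\Bigr)^{d+\alpha}\frac gn .
\]
\end{lemma}

\begin{proof}
Let $x<n/8$, and let $\lambda\le n/2$ be dyadic. Fix a class of rays as in \eqref{e:classes} and a residue modulo $x+1$. As $\xi$ ranges over the class and $r$ over the residue, the portions between the ends of $\xi[r-x]$ and $\xi[r]$ are disjoint paths of $F$. So at most $4d(2n+1)(x+1)X_\lambda(F)$ crossings in $\cC$ have an $x$-cap of diameter at least $\lambda$. By \eqref{e:reg}, they have measure at most $C(n/\lambda)^{d+\alpha}x/n$. Taking $(x,\lambda)=(16\ell,n/64)$ and $(x,\lambda)=(g,\ell)$ handles \ref{T1} and \ref{T2}.

If the part of the arm beyond the end of $\xi[r]$ has diameter less than $\ell$, then $H(\xi)-\ell<r\le H(\xi)$. This holds for at most $\ell$ values of $r$ per ray, so \eqref{e:rays} handles \ref{T3}.
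\end{proof}

\subsection{Confined crossings are abundant}

\begin{proposition}\label{p:confined}
For every $\e>0$ there is $\kappa=\kappa(d,\alpha,\e)>0$ such that for every $B\subset I_n$ with $|B|\ge\e n$,
\[
\mm\bigl(\{\pi\in\cC:\ \pi\text{ is confined and has span in }B\}\bigr)\ge\kappa .
\]
\end{proposition}

\begin{proof}
Let $\cC_k$ be the set of $\pi\in\cC$ whose span $r$ lies in $B$ and which satisfy $w_j(\pi)>r$ for at most $k$ coordinates $j$. We have to bound $\mm(\cC_0)$ from below. Every arm has width at least $n$ in some direction $i$. For each $r\in B$, it therefore contains an $(i,a,r)$-crossing for at least $n/2$ values of $a$. Thus $\mm(\cC_{d-1})\ge\e/2$. We claim that for $k\ge1$ and $K\ge1$,
\begin{equation}\label{e:transport}
\#\{\pi\in\cC_k:\ \pi\text{ is $K$-generic}\}\le(1+4dK)\,|\cC_{k-1}| .
\end{equation}
Together with Lemma \ref{l:generic}, this gives $\mm(\cC_{k-1})\ge(\mm(\cC_k)-C/K)/(1+4dK)$. The proposition follows by applying this bound $d-1$ times, each time choosing $K$ so that $C/K$ is at most half of the current lower bound on $\mm(\cC_k)$.

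We prove \eqref{e:transport} by transporting mass. Let $\pi\in\cC_k\setminus\cC_{k-1}$ be $K$-generic, with span $r$. Choose $j$ with $w_j(\pi)>r$, and put $t(\pi):=w_j(\pi)-r+1$. There are $t(\pi)$ values of $a'$ for which $\pi$ contains a $(j,a',r)$-crossing. Choose one such crossing for each $a'$, and let $\pi$ send it mass $1/t(\pi)$. Every recipient lies in $\cC_{k-1}$, because its $j$th width is $r$ and no width has increased. So it suffices to show that a fixed recipient $\pi'$, of direction $j$ and span $r$, receives mass at most $4K$ from the senders of any one direction $i$.

Suppose there are $m\ge2$ such senders; the case $m\le1$ is trivial. All of them contain $\pi'$, so they are $(i,a,r)$-crossings for distinct values of $a$. Let $\pi$ be one of them. There is another, $\tilde\pi$, whose value of $a$ differs from that of $\pi$ by some $x\ge(m-1)/2$ with $x\ge1$.

Suppose first that $\pi$ crosses $[a,a+r]$ and $\tilde\pi$ crosses $[a-x,a+r-x]$. Both are subpaths of one arm and they share an edge. Their intersection is therefore a path, each of whose endpoints is an endpoint of $\pi$ or of $\tilde\pi$. The top of $\pi$ is not on $\tilde\pi$, and the bottom of $\tilde\pi$ is not on $\pi$. So the intersection runs from the bottom of $\pi$ to the top of $\tilde\pi$. It thus equals $\xi[r-x]$, where $\xi$ is the ray of $\pi$ starting from its bottom. If instead $\tilde\pi$ lies above $\pi$, the same holds with the ray starting from the top.

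In either case $\xi[r-x]$ contains $\pi'$, so $w_j(\xi[r-x])\ge r$. By \eqref{e:generic}, $t(\pi)\ge x/K\ge(m-1)/(2K)$. The total mass received from direction $i$ is thus at most $2Km/(m-1)\le4K$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

The other ingredient is the following anti-concentration estimate, whose proof occupies Section \ref{s:anti}.

\begin{proposition}\label{p:anti}
For every $\delta>0$ there are $\eta>0$ and $n_0$, depending only on $d,\alpha,\delta$, such that if $n\ge n_0$ then
\[
\mm\bigl(\{\pi\in\cC:\ \pi\text{ is confined and }\Room(\pi)\le\eta\,n^{d-1}/N\}\bigr)\le\delta .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\alpha\ge1$ and $\e'>0$. Let $\kappa=\kappa(d,\alpha,\e')$ be given by Proposition \ref{p:confined}, and let $\eta,n_0$ be given by Proposition \ref{p:anti} with $\delta=\kappa/2$. Set
\[
c:=\min\Bigl\{\frac12,\ \frac{\kappa\eta}{8d\,3^d}\Bigr\}.
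\]
We claim that for every $\alpha$-regular $n\ge n_0$, the set $B:=\{r\in I_n:q(r)<c\}$ has fewer than $\e'n$ elements.

Suppose not, and let $\cS$ be the set of confined crossings in $\cC$ with span in $B$. By the two propositions, the elements of $\cS$ with $\Room(\pi)>\eta n^{d-1}/N$ have measure at least $\kappa/2$. Hence
\begin{equation}\label{e:lower}
\E\sum_{\pi\in\cS}\Room(\pi)\ge\frac\kappa2\,Nn^2\cdot\frac{\eta\,n^{d-1}}N=\frac{\kappa\eta}2\,n^{d+1}.
\end{equation}
The sum counts the pairs $(\pi,Q)$ in which $\pi\in\cS$ and $Q$ is a cube that contains $\pi$ and has side equal to the span of $\pi$. Fix a cube $Q$ of side $r\in B$ and a direction $i$. The crossings of direction $i$ paired with $Q$ are edge-disjoint open paths in $Q$ that join the same two opposite faces. By the BK inequality, their expected number is at most $\sum_{k\ge1}q(r)^k\le2c$. At most $(3n)^d$ cubes of side $r$ meet $\Lambda_n$, and $|B|\le n$. So the left side of \eqref{e:lower} is at most $2cd\,3^dn^{d+1}\le\kappa\eta\,n^{d+1}/4$. This contradiction proves the claim.

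The integers up to $R$ are covered by the sets $I_{2^k}$ with $k\le\log_2R+3$. A regular scale $2^k\ge n_0$ contributes at most $8\e'$ to the sum in \eqref{e:main}, and any other scale contributes at most $1$. By Lemma \ref{l:density},
\[
\sum_{r\le R:\ q(r)<c}\frac1r\le\Bigl(8\e'+\frac{3d}{\alpha+3d}\Bigr)\log_2R+O(1).
\]
Taking $\e'$ small and $\alpha$ large proves the theorem.
\end{proof}

\subsection{Anti-concentration of the widths}\label{s:anti}

\begin{proof}[Proof of Proposition \ref{p:anti}]
Using Lemmas \ref{l:generic} and \ref{l:tame}, choose $K$, then the ratio $\ell/n$, and then the ratio $g/n$, so that the crossings that are not both $K$-generic and $(\ell,g)$-tame have measure at most $\delta/2$. Take $n_0$ large enough that $g\ge1$. In this proof, constants may depend on these three choices.

Put $V:=\eta n^{d-1}/N$. Call $\pi\in\cC$ a \emph{tie} if it is $K$-generic, $(\ell,g)$-tame and confined, and $\Room(\pi)\le V$. At most $dn^2$ triples $(i,a,r)$ occur in $\cC$. It therefore suffices to show that if $\eta$ is small, then for each fixed triple
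\begin{equation}\label{e:goal}
\E\,\#\{\text{ties that are $(i,a,r)$-crossings}\}\le\frac{\delta N}{2d}.
\end{equation}
The argument is the same in every direction, so we take $i=1$. We write $b:=a+r$. From now on every tie is a $(1,a,r)$-crossing.

\medskip\noindent
\textbf{Step 1: The widths are determined by the caps.}
For a path $\zeta$ and signs $\sigma=(\sigma_2,\dots,\sigma_d)\in\{\pm1\}^{d-1}$, define
\[
\Cor_\sigma(\zeta):=\Bigl(\max_{x\in\zeta}\sigma_jx_j\Bigr)_{j=2}^d\in\Z^{d-1},
\]
and let $\mathbf r:=(r,\dots,r)\in\Z^{d-1}$. Let $\pi$ be a tie, with top $g$-cap $\zeta^+$ and bottom $g$-cap $\zeta^-$. We claim that for some $\sigma$,
\begin{equation}\label{e:corner}
\hyp{\mathbf r-\Cor_\sigma(\zeta^+)-\Cor_{-\sigma}(\zeta^-)}\le V':=(Kn/g)^{d-1}V .
\end{equation}

Fix $j\ge2$, and suppose first that $r-w_j(\pi)+1<g/K$. Then \eqref{e:generic} with $x=g$ shows that $w_j(\xi[r-g])<w_j(\pi)$ for both rays $\xi$ of $\pi$. So one of the two extreme values of $x_j$ on $\pi$ is attained only on $\zeta^+$, and one is attained only on $\zeta^-$. The caps are disjoint, so these are different extremes. For a suitable $\sigma_j$, the $j$th entry of the vector in \eqref{e:corner} is therefore exactly $r-w_j(\pi)$.

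Otherwise take $\sigma_j=1$. The $j$th entry then lies in $[0,2r]$, and $2r+1\le n\le(Kn/g)(r-w_j(\pi)+1)$. Multiplying over $j$ proves \eqref{e:corner}.

\medskip\noindent
\textbf{Step 2: Local lists of corners.}
Define
\begin{align*}
A^+&:=\Lambda_n\cap\{x_1\ge a+16\ell\},& D^+&:=\Lambda_{3n}\cap\{x_1>a+8\ell\},\\
A^-&:=\Lambda_n\cap\{x_1\le b-16\ell\},& D^-&:=\Lambda_{3n}\cap\{x_1<b-8\ell\},
\end{align*}
and let $A^0:=A^+\cap A^-$ and $D^0:=D^+\cap D^-$. For $*\in\{+,-,0\}$ put $F^*:=F(A^*,D^*)$ and $W^*:=W_\ell(F^*)$.

Let $G^+$ be a uniformly random translate of $\{0\}\times\ell\Z^{d-1}$ inside the hyperplane $\{x_1=b\}$, intersected with $\Lambda_{2n}$. Define $G^-$ in the same way in $\{x_1=a\}$. The two translates are independent of each other and of the labels. Recall $F_y$ and $W_y$ from \eqref{e:local}, and let
\[
W:=W^+\cup W^-\cup\bigcup_{y\in G^+\cup G^-}W_y .
\]
By \eqref{e:reg} and Lemma \ref{l:check}, each of $\E|W^0|$, $\E|W_y|$ and $\E|W|$ is at most $CN$.

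Call a tie \emph{crowded} if it contains at least $M$ points of $W$. Each vertex lies on at most two ties, so the expected number of crowded ties is at most $2\E|W|/M$. Fix $M$ so that this is at most $\delta N/(4d)$. Constants may now depend on $M$ as well.

If an oriented path $\omega$ starts in $\{x_1\le b-g\}$ and reaches $\{x_1=b\}$, let $\Top(\omega)$ be its portion between the first visit to $\{x_1=b-g\}$ and the first visit to $\{x_1=b\}$. For other paths $\Top(\omega)$ is undefined, and they are omitted from the following sets. For $y\in\{x_1=b\}$, signs $\sigma$ and $v\in A^0$, define
\begin{align*}
Q_{y,\sigma}&:=\{\Cor_\sigma(\Top(\omega)):\ \omega\text{ is an $M$-route of $F_y$ from a point of }W_y\},\\
Q^+_\sigma&:=\textstyle\bigcup_{y\in G^+}Q_{y,\sigma},\\
\cY^+_\sigma(v)&:=Q^+_\sigma\cap\{\Cor_\sigma(\Top(\omega)):\ \omega\text{ is an $M$-route of $F^+$ from }v\}.
\end{align*}
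Define $\cY^-_\sigma(v)$ symmetrically, exchanging the roles of the two faces of the slab and using $F^-$ and $G^-$. By Lemma \ref{l:check}(b),
\begin{equation}\label{e:listsize}
|\cY^\pm_\sigma(v)|\le(2d)^{M+1},\qquad \E|Q_{y,\sigma}|\le(2d)^{M+1}\,\E|W_y|\le CN .
\end{equation}

Let $\cF^0$ be the $\sigma$-field generated by the labels in $D^0$. For $y\in G^+$, the box $\Lambda_{8\ell}(y)$ is contained in $D^+$ and disjoint from $D^0$. This has two consequences.

First, $\cY^+_\sigma(v)$ is a function of $G^+$ and the labels in $D^+$. Likewise $\cY^-_{-\sigma}(v)$ is a function of $G^-$ and the labels in $D^-$. Every edge lying in both $D^+$ and $D^-$ lies in $D^0$. Hence
\begin{equation}\label{e:indep}
\cY^+_\sigma(v)\text{ and }\cY^-_{-\sigma}(v)\text{ are conditionally independent given }\cF^0 .
\end{equation}

Second, $Q^+_\sigma$ is independent of $\cF^0$. Each point $y$ of the hyperplane belongs to $G^+$ with probability at most $\ell^{1-d}$. Translating $y$ by $(0,z_2,\dots,z_d)$ translates the law of $Q_{y,\sigma}$ by $(\sigma_jz_j)_{j\ge2}$. So for every $u\in\Z^{d-1}$, with $y_0=(b,0,\dots,0)$,
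\begin{equation}\label{e:atoms}
\P\bigl(u\in\cY^+_\sigma(v)\mid\cF^0\bigr)\le\ell^{1-d}\sum_{y:\,y_1=b}\P(u\in Q_{y,\sigma})=\ell^{1-d}\,\E|Q_{y_0,\sigma}|\le\frac{CN}{n^{d-1}} .
\end{equation}
The same bound holds for $\cY^-_\sigma(v)$.

\medskip\noindent
\textbf{Step 3: The corners of a tie appear in the lists.}
Let $\pi$ be a tie that is not crowded, oriented from bottom to top. We claim that $\pi$ has an interior vertex $v\in W^0$ such that for all $\sigma$,
\begin{equation}\label{e:inlist}
\Cor_\sigma(\zeta^+)\in\cY^+_\sigma(v),\qquad \Cor_{-\sigma}(\zeta^-)\in\cY^-_{-\sigma}(v).
\end{equation}

Since the $16\ell$-caps are disjoint, the last visit of $\pi$ to $\{x_1=a+16\ell\}$ precedes its first visit to $\{x_1=b-16\ell\}$. The portion between these visits lies in $A^0$ and has diameter at least $r-32\ell\ge\ell$. By \eqref{e:mono} it is a path of $F^0$, so it contains a point $v\in W^0$. By symmetry we only verify the first statement in \eqref{e:inlist}.

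The portion of $\pi$ from $v$ to the top lies in $A^+$. By \ref{T3}, the arm continues from the top by a path of diameter exactly $\ell$, which also lies in $A^+$. By \eqref{e:mono} these are paths of $F^+$, so the continuation meets $W^+$. Stop it at its first point in $W^+$. Since $\pi$ has fewer than $M$ points in $W$, we obtain an $M$-route $\omega$ of $F^+$ from $v$. As $v$ precedes $\zeta^+$ on $\pi$, we have $\Top(\omega)=\zeta^+$.

Next choose $y\in G^+$ within distance $\ell$ of the top of $\pi$. Extend $\zeta^+$ backward along $\pi$, and forward along the arm, by paths of diameter exactly $\ell$. By \ref{T2} the result lies in $\Lambda_{3\ell}(y)$, and by \eqref{e:mono} it is a path of $F_y$. Stop each of the two extensions at its first point in $W_y$. The resulting path $\omega'$ has at most one checkpoint outside $\pi$, so it is an $M$-route of $F_y$ from a point of $W_y$. Again $\Top(\omega')=\zeta^+$. Thus $\Cor_\sigma(\zeta^+)\in Q^+_\sigma$, and \eqref{e:inlist} follows.

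\medskip\noindent
\textbf{Step 4: The small-ball estimate.}
A vertex is an interior vertex of at most one tie. By \eqref{e:corner} and \eqref{e:inlist}, the number of ties that are not crowded is therefore at most
\[
\sum_\sigma\sum_{v\in W^0}\#\bigl\{(u,u')\in\cY^+_\sigma(v)\times\cY^-_{-\sigma}(v):\ \hyp{\mathbf r-u-u'}\le V'\bigr\}.
\]
Condition on $\cF^0$, which determines $W^0$. For fixed $\sigma$ and $v$, put
\[
\mu(u):=\P(u\in\cY^+_\sigma(v)\mid\cF^0),\qquad\nu(u'):=\P(\mathbf r-u'\in\cY^-_{-\sigma}(v)\mid\cF^0).
\]
By \eqref{e:indep}, the conditional expectation of the corresponding term is $\sum_{u,u'}\mu(u)\nu(u')\1\{\hyp{u-u'}\le V'\}$. By \eqref{e:listsize} and \eqref{e:atoms}, Lemma \ref{l:ball} applies with $S=(2d)^{M+1}$ and $\rho=CN/n^{d-1}$. It bounds this sum by
\[
C\bigl(V'N/n^{d-1}\bigr)^{1/2}\le C\eta^{1/2}.
\]
Since $\E|W^0|\le CN$, the expected number of ties that are not crowded is at most $C\eta^{1/2}N$. The constant does not depend on $\eta$, so this is at most $\delta N/(4d)$ once $\eta$ is small. Adding the crowded ties proves \eqref{e:goal}.
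\end{proof}

\section{Crossing the cube at every scale}\label{s:all}

In this section we prove Theorem \ref{t:all}. We assume \eqref{e:H} throughout, and constants may depend on it.

\subsection{Ties at a fixed span}

We first note that
\begin{equation}\label{e:bounded}
\sup_{\ell\ge1}N(\ell)<\infty .
\end{equation}
Indeed, for $\ell\ge3K_0$ put $m=\lfloor\ell/(3K_0)\rfloor$, and cover $\Lambda_\ell$ by boundedly many boxes $\Lambda_m(x)$. A path in $\Lambda_\ell$ of diameter at least $\ell$ meets one of them, and then leaves $\Lambda_{K_0m}(x)$. By \eqref{e:H} and the BK inequality, the expected maximal number of disjoint open paths doing so is bounded for each $x$.

Now fix a large integer $r$, and let $n$ be the dyadic integer with $r\in I_n$. Define $\Gamma$ and $\cC$ as in Section \ref{s:most}, and put $\ell:=n/512$. By \eqref{e:cover} and \eqref{e:bounded}, we have $\E|W_y|\le C$. Because of this bound, we can treat one coordinate at a time and need not average over $r$.

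\begin{lemma}\label{l:notie}
Let $i\ne j$, $a\in\Z$ and $1\le L\le n/16$. The probability that $\cC$ contains an $\ell$-padded $(i,a,r)$-crossing $\pi$ with $|w_j(\pi)-r|\le L$ is at most $CL/n$.
\end{lemma}

\begin{proof}
For $y\in\Z^d$, take every $2$-route of $F_y$ from a point of $W_y$, and stop it at its first visit to $\{x_i=a\}\cup\{x_i=a+r\}$, if there is one. Let $E_y\subset\Z$ be the set of all maxima and minima of $x_j$ over these stopped paths. It depends only on the labels in $\Lambda_{8\ell}(y)$, and $\E|E_y|\le C$. Translating $y$ in direction $j$ translates the law of $E_y$ by the same amount. So if all the other coordinates of $y$ are fixed,
\begin{equation}\label{e:sumy}
\sum_{y_j\in\Z}\P(t\in E_y)\le C\qquad\text{for every }t\in\Z .
\end{equation}

Let $\pi$ be as in the statement, and let $u$ be a vertex of $\pi$ at which $x_j$ is maximal or minimal. We claim that $u_j\in E_y$ for all $y\in\Lambda_\ell(u)$. This is clear if $u\in W_y$. Otherwise, since $\pi$ is $\ell$-padded, the arm continues from $u$ in both directions by paths of diameter $\ell$, which are paths of $F_y$ by \eqref{e:mono}. Stop both at their first point in $W_y$. Their union has exactly two checkpoints and has diameter at most $2\ell<r$. It therefore misses one of the endpoints of $\pi$, and on that side it ends at an interior vertex of $\pi$. View it as a $2$-route from this vertex. Once stopped, it is contained in $\pi$ and still contains $u$. This proves the claim.

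Let $u$ and $u'$ be vertices of $\pi$ at which $x_j$ is maximal and minimal, respectively. Then $u_j-u'_j\ge r-L>32\ell$. Hence each of the at least $\ell^{2d}$ pairs $(y,y')\in\Lambda_\ell(u)\times\Lambda_\ell(u')$ has the following properties:
\begin{enumerate}[label={\rm(\roman*)}]
\item $y,y'\in\Lambda_{2n}$, and the boxes $\Lambda_{8\ell}(y)$ and $\Lambda_{8\ell}(y')$ are disjoint;
\item $|t-t'-r|\le L$ for some $t\in E_y$ and $t'\in E_{y'}$.
\end{enumerate}
Under (i), the sets $E_y$ and $E_{y'}$ are independent. Summing first over $y_j$ and using \eqref{e:sumy}, we see that the expected number of pairs satisfying (i) and (ii) is at most $CLn^{2d-1}$. The lemma follows from Markov's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{t:all}}

It suffices to treat large side lengths $r$, since for bounded $r$ a straight crossing is open with probability bounded below. Let $\theta\le1/4$ be a negative power of two, to be chosen, and put $L_k:=\theta^kn/4$ for $0\le k\le d$. We take $r$ large enough that $L_d\ge2$. Let $\mathcal G$ be the event that for all $1\le k\le d$, all $i\ne j$ and all $a\in L_{k-1}\Z\cap[-n,n]$, every $\ell$-padded $(i,a,r)$-crossing $\pi\in\cC$ satisfies
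\[
|w_j(\pi)-r|>L_k .
\]
By Lemma \ref{l:notie} and a union bound, $\P(\mathcal G^c)\le C\theta$. By \eqref{e:N}, there is at least one arm with probability at least $c_0$. Fix $\theta$ so that $\P(\mathcal G\cap\{\Gamma\ne\varnothing\})\ge c_0/2$, and assume that this event occurs.

An arm contains an $(i,a,n)$-crossing for some $i$ and $a$. This in turn contains an $(i,a+n/4,n/2)$-crossing $\pi_0$. All subpaths of $\pi_0$ are $\ell$-padded, and $w_i(\pi_0)=n/2\ge r+L_0$.

Suppose that we have found $\pi_{k-1}\subset\pi_0$ and a direction $i_k$ with $w_{i_k}(\pi_{k-1})\ge r+L_{k-1}$. Then $\pi_{k-1}$ contains an $(i_k,a,r)$-crossing $\pi_k$ with $a\in L_{k-1}\Z$. On $\mathcal G$, each $j\ne i_k$ satisfies either $w_j(\pi_k)<r-L_k$ or $w_j(\pi_k)>r+L_k$. If the second alternative holds for some $j$, we continue with $i_{k+1}:=j$. Otherwise we stop. The directions $i_1,i_2,\dots$ are distinct, because the width in a direction that has been used is at most $r$ from then on. So the procedure stops at some $k\le d$.

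At that point $\pi_k$ is an open $(i_k,a,r)$-crossing with $a\in L_d\Z$, and all of its other widths are less than $r-L_d$. It therefore crosses, in the long direction, a box congruent to
\[
[0,r]\times[0,r-L_d/2]^{d-1}
\]
that meets $\Lambda_n$ and has its lowest corner in $(L_d/2)\Z^d$. The number of such boxes is bounded by a constant depending only on $d$ and $\theta$, and they all have the same crossing probability. This probability is thus bounded below. Since $L_d/2\ge\theta^dr/2$, the theorem follows. \qed

\appendix

\section{Proof of Lemma \ref{l:check}}\label{a:check}

Root each component of $F$. The \emph{apex} of a path is its vertex closest to the root. Start with $W_0=\varnothing$. As long as some path of diameter at least $\ell$ avoids $W_0$, choose one whose apex is as deep as possible, and add that apex to $W_0$. The final set $W_0$ satisfies (a).

The chosen paths are disjoint. Indeed, the apex of a later path is no deeper than the apex $t$ of an earlier one. If the two paths shared a vertex, which is necessarily $t$ or a descendant of $t$, then the later path would pass through $t$. This is excluded by its choice. Hence $|W_0|\le X_\ell(F)$.

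Let $T$ be the union of all paths of $F$ with both endpoints in $W_0$. All leaves of $T$ lie in $W_0$, so $T$ has at most $|W_0|$ vertices of degree at least three. Add these to $W_0$ to obtain $W$. Then $|W|\le2X_\ell(F)$.

Every component of $F\setminus W$ is joined to $W$ by at most two edges. Otherwise three such edges would lead to three distinct points of $W$. The vertex at which the paths between these points meet would lie in the component and have degree at least three in $T$, which is impossible. It follows that from any vertex $v$, at most $2d$ points of $W\setminus\{v\}$ can be reached without passing through another point of $W\setminus\{v\}$. A path in a forest is determined by its endpoints, so the number of paths in (b) is at most $\sum_{m=0}^M(2d)^m\le(2d)^{M+1}$. \qed

\section{Proof of Lemma \ref{l:ball}}\label{a:ball}

The discrete Hardy--Littlewood--P\'olya inequality \cite[Theorem 381]{HLP52} states in particular that for $f,h:\Z\to[0,\infty)$,
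\[
\sum_{s\ne t}\frac{f(s)h(t)}{|s-t|^{1/2}}\le C\|f\|_{4/3}\|h\|_{4/3}.
\]
The diagonal sum $\sum_sf(s)h(s)$ is at most $\|f\|_2\|h\|_2\le\|f\|_{4/3}\|h\|_{4/3}$. So the same bound holds for the full sum with kernel $(|s-t|+1)^{-1/2}$.

This extends to products. Apply the one-dimensional bound in the last coordinate, and then use induction on $k$ for the functions $\bar u\mapsto\|\mu(\bar u,\cdot)\|_{4/3}$ and $\bar u\mapsto\|\nu(\bar u,\cdot)\|_{4/3}$ on $\Z^{k-1}$. The result is
\[
\sum_{u,u'\in\Z^k}\frac{\mu(u)\nu(u')}{\hyp{u-u'}^{1/2}}\le C_k\|\mu\|_{4/3}\|\nu\|_{4/3}.
\]
Finally, $\1\{\hyp{u-u'}\le V\}\le V^{1/2}\hyp{u-u'}^{-1/2}$, and both norms on the right are at most $\rho^{1/4}S^{3/4}$. \qed

\end{document}
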